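\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Centre-Stable Manifold as a Threshold]{The Centre-Stable Manifold as a Threshold for the Nonradial Cubic Schr\"odinger Equation in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the equation
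\begin{equation}\label{NLS}
i\partial_t\psi+\Delta\psi+|\psi|^2\psi=0
\end{equation}
in $\R^3$, without symmetry assumptions. Let $\mc N$ be the set of all $\dot H^{1/2}$ data that resolve into one ground state soliton and radiation of arbitrary size.

Through each point of $\mc N$ passes a smooth hypersurface, contained in $\mc N$, on one side of which solutions scatter to zero. In $H^1$, solutions on the other side blow up in finite time. Every solution that remains $\dot H^{1/2}$-close to the solitons belongs to $\mc N$, with no hypothesis on its scale or velocity. The hypersurface through the ground state is not real-analytic.

As a consequence, the nine-set classification of Nakanishi--Schlag holds without radial symmetry.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Let $\phi>0$ be the radial ground state, $-\Delta\phi+\phi=\phi^3$. Scaling, gauge transformations, boosts and translations form a group $\mc G$, which acts by
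$$
gf(x)=\alpha e^{i\Gamma+iv\cdot(x-y)}f(\alpha(x-y)).
$$
The soliton manifold is $\sol=\mc G\phi$. A solution \emph{blows up} if its forward lifespan is finite. A global solution \emph{scatters to zero} if $\psi(t)=e^{it\Delta}\psi_++o_{\dot H^{1/2}}(1)$ as $t\to\infty$, for some $\psi_+\in\dot H^{1/2}$. It \emph{scatters to a soliton} if
\begin{equation}\label{res}
\psi(t)=g(t)\phi+e^{it\Delta}\psi_++o_{\dot H^{1/2}}(1),\qquad \alpha(t)\to\alpha_\infty>0,\quad v(t)\to v_\infty .
\end{equation}
Let $\mc N\subset\dot H^{1/2}$ be the set of data for which \eqref{res} holds. It is invariant under the flow.

The linearization at $\phi$ has a single growing mode $e_+$, normalized in Section \ref{setting}. We measure radiation by
$$
\|f\|_Z=\big\||\nabla|^{1/2}e^{it\Delta}f\big\|_{L^2_tL^6_x\cap L^8_tL^{12/5}_x((0,\infty)\times\R^3)}\les\|f\|_{\dot H^{1/2}}.
$$
For every $f\in\dot H^{1/2}$, however large, $\|e^{it\Delta}f\|_Z\to0$ as $t\to\infty$. Put
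$$
\mc B=\{z_0\in\dot H^{1/2}\mid\|z_0\|_Z<\eps_0\},\qquad V(\sol)=\sol+\mc B .
$$
The set $V(\sol)$ contains a uniform $\dot H^{1/2}$ neighborhood of $\sol$.

\begin{theorem}[Main result]\label{main}
There exist $\eps_0,h_0>0$ and, for each $g_0\in\mc G$, a $C^\infty$ function $h_{g_0}:\mc B\to(-h_0,h_0)$ with $|h_{g_0}(z_0)|\les\|z_0\|_Z$, such that the solutions of \eqref{NLS} with data
\begin{equation}\label{data}
\psi(0)=g_0(\phi+he_+)+z_0,\qquad |h|<h_0,\quad z_0\in\mc B,
\end{equation}
have the following properties.
\begin{enumerate}
\item[1.] If $h=h_{g_0}(z_0)$, then $\psi$ scatters to a soliton, in $H^1$ when $z_0\in H^1$. Moreover $\|\psi-g(t)\phi\|_{L^8_tL^4_x}\les\|z_0\|_Z$ and, for $t\ge0$,
$$
\|\psi(t)-g(t)\phi\|_{\dot H^{1/2}}+\frac{|\alpha(t)-\alpha_0|+|v(t)-v_0|}{\alpha_0}\le C(v_0/\alpha_0)\|z_0\|_{\dot H^{1/2}}.
$$
\item[2.] If $h<h_{g_0}(z_0)$, then $\psi$ scatters to zero.
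\item[3.] If $h>h_{g_0}(z_0)$, then $\psi$ leaves $V(\sol)$. For every $z_*\in\mc B\cap H^1$ there is a neighborhood of $(h_{g_0}(z_*),z_*)$ in $\R\times H^1$ in which $h>h_{g_0}(z_0)$ implies blowup.
\item[4.] Any solution that stays in $V(\sol)$ throughout its forward lifespan is global and falls under case 1. Any solution that scatters to a soliton falls under case 1 when restarted at a large time.
\item[5.] The function $h_{\id}$ is not real-analytic at $0$, even when restricted to $H^1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{global}
Every point of $\mc N$ lies on a local $C^\infty$ hypersurface of $\dot H^{1/2}$, contained in $\mc N$, one side of which scatters to zero. The set $\mc N\cap H^1$ is an embedded $C^\infty$ hypersurface of $H^1$. Near each of its points it separates scattering to zero from blowup.
\end{corollary}

There is no restriction here on the mass $M=\|\psi\|_2^2$, the momentum $P=\Im\int\bar\psi\nabla\psi$ or the energy $E=\frac12\|\nabla\psi\|_2^2-\frac14\|\psi\|_4^4$. Slightly above the ground state we classify all solutions.

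\begin{theorem}\label{nine}
There exists $\eps_*>0$ such that, in each time direction, every $H^1$ solution with
$$
M[\psi]E[\psi]-\tfrac12|P[\psi]|^2<M[\phi]E[\phi]+\eps_*
$$
scatters to zero in $H^1$, scatters to a soliton in $H^1$, or blows up in finite time. All nine combinations occur. In this region the hypersurfaces $\mc N\cap H^1$ and $\overline{\mc N}\cap H^1$ meet transversally.
\end{theorem}

Here the bar denotes complex conjugation. Two questions are left open. We do not prove blowup for all the data in case 3, because the virial argument needs closeness to $\mc N$ in $H^1$. We also do not prove that the solutions in Theorem \ref{nine} that blow up in both directions form an open set.

\subsection{Background and history of the problem}
Schlag \cite{Sch} constructed a codimension-one set of asymptotically stable data in $H^1\cap W^{1,1}$. Beceanu \cite{Be} obtained an invariant centre-stable manifold in a small $\dot H^{1/2}$ neighborhood of $\sol$. His theorem characterizes it among solutions that stay close to $\sol$ and satisfy a further hypothesis, which limits their drift in scale and velocity. It does not determine the fate of solutions off the manifold.

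Theorem \ref{main} allows large radiation, removes the drift hypothesis, and treats the two sides. By part 4, the manifold agrees near $\sol$ with that of \cite{Be}. Thus part 5 corrects the assertion made there that the manifold is real-analytic. We do not use the nonlinear results of \cite{Be}. Nor do we reprove the endpoint bounds stated there, namely $L^2_t\dot W^{1/2,6}_x$ for the radiation and bounded variation for the parameters.

Below the ground state, scattering is due to Holmer--Roudenko \cite{HR} and Duyckaerts--Holmer--Roudenko \cite{DHR}. Duyckaerts--Roudenko treated the threshold \cite{DR1} and gave criteria above it for data of finite variance \cite{DR2}. Nakanishi--Schlag \cite{NS} proved the radial case of Theorem \ref{nine}, and the separation property for radial $H^1$ data in that energy range. Their one-pass theorem relies on the radial Sobolev inequality. For the energy-critical wave equation, Krieger--Nakanishi--Schlag \cite{KNS} extended the threshold manifold to large radiation.

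Blowup without symmetry or finite variance was obtained only recently, by Yang \cite{Y}, and extended to other powers by Liu--Yang \cite{LY}. These results require $ME<M[\phi]E[\phi]$. We use Yang's virial multiplier, in a regime where no conservation law keeps the solution away from the ground state.

\subsection{Setting and notations}\label{setting}
We write $\la f_1,f_2\ra=\Re\int f_1\bar f_2$ and $L^qL^p=L^q_tL^p_x$. Operators are real-linear.

\emph{Local theory.} Let $X$ be the completion of the Schwartz space under
$$
\|f\|_X=\|e^{it\Delta}f\|_{L^8((0,\infty);L^4)}\les\|f\|_Z .
$$
All of $\mc G$, boosts included, acts isometrically on $X$. Schwartz functions define bounded functionals on $X$, so Littlewood--Paley pieces satisfy $\|f_N\|_\infty\les N\|f\|_X$. The dispersive estimate and fractional integration give
\begin{equation}\label{kato}
\Big\|\int_0^te^{i(t-s)\Delta}F(s)\,ds\Big\|_{L^8L^4\cap L^\infty X}\les\|F\|_{L^{8/3}L^{4/3}}.
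\end{equation}
We use the following standard consequences of \eqref{kato}, the Strichartz estimates \cite{KT} and the fractional Leibniz rule; see \cite{Caz}. The flow $\Upsilon_t$, $t\geq0$, is smooth on an open subset of $X$. It is a local diffeomorphism of $\dot H^{1/2}$ and of $H^1$. In these two spaces a solution continues as long as its $L^8L^4$ norm is finite, and it scatters to zero exactly when this norm is finite on $(0,\infty)$. The last condition is open in $X$.

\emph{The spectrum.} The linearized operator is
$$
\A f=i(\Delta-1)f+i\phi^2(2f+\bar f).
$$
Its generalized kernel is spanned by the components of $\mc D\phi$, where $\mc D=(1+x\cdot\nabla,\ i,\ ix,\ -\nabla)$, and $\A^2$ vanishes on it. There are two simple real eigenvalues $\pm\sigma$, with radial eigenfunctions $e_+$ and $e_-=\bar e_+$. These decay exponentially, together with their derivatives. Denote the Riesz projections by $P_0$, $P_\pm$, and put $P_c=1-P_0-P_+-P_-$. Then $P_0f=0$ means $\la if,\mc D\phi\ra=0$. Also $P_+f=\lambda(f)e_+$, where $\lambda(f)$ is a constant multiple of $\la if,e_-\ra$. See \cite{Sch} for these facts.

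There are no other eigenvalues, and the thresholds $\pm i$ are not resonances. On $[-i,i]$ this follows, by \cite{Sch}, from the gap property of Costin--Huang--Schlag \cite{CHS} and Li--Yang \cite{LiY}. Embedded eigenvalues are excluded by Kim \cite{Kim}, following computer-assisted work of Marzuola--Simpson and Li--Yang cited there. Hence, by \cite{Sch,ES},
\begin{equation}\label{disp}
\|e^{t\A}P_c\|_{L^2\to L^2}\les1,\qquad\|e^{t\A}P_c\|_{L^1\to L^\infty}\les|t|^{-3/2}.
\end{equation}

\emph{Results of Duyckaerts--Roudenko.} The Hessian of $E+M/2$ at $\phi$ is $i\A$. By \cite[Section 2]{DR1},
\begin{equation}\label{coer}
\la i\A f,f\ra\gtrsim\|f\|_{H^1}^2\quad\text{if }f\perp i\phi,\ \nabla\phi,\ \Delta\phi .
\end{equation}
Since $\la i\A e_+,e_+\ra=0$, it follows that $e_+\not\perp\Delta\phi$. We normalize $\la\nabla\phi,\nabla e_+\ra=1$. Reversing time in the solution $Q^-$ of \cite[Section 3]{DR1} gives a global solution $U$ that scatters to zero as $t\to\infty$ and satisfies
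\begin{equation}\label{U}
e^{-it}U(t)=\phi-e^{\sigma t}e_++O_{H^1}(e^{2\sigma t}),\qquad t\to-\infty .
\end{equation}
Finally, by \cite[Section 3]{DR2}, a global $H^1$ solution scatters to zero if
\begin{equation}\label{crit}
\limsup_{t\to\infty}M[\psi]\|\psi(t)\|_4^4<M[\phi]\|\phi\|_4^4 .
\end{equation}

\subsection{Proof outline}
We first control the solution until its unstable coordinate reaches a small level $\delta$. The difficulty lies at low frequencies. The $L^2L^\infty$ Strichartz estimate fails for $\dot H^{1/2}$ data \cite{GLNY}, so we cannot assume that the radiation seen by a moving soliton is square integrable in time. We subtract an explicit corrector instead, and show that the nonintegrable part of $\dot\alpha$ is a time derivative.

A shooting argument then produces the manifold. Invariant cones, as in Bates--Jones \cite{BJ}, give uniqueness and smoothness. Solutions that exit on the negative side follow $U$.

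On the positive side we adapt the no-return argument of \cite{NS} to Yang's multiplier. This needs two further observations. The errors in the virial inequality vanish near the core of the soliton. The multiplier is also stable under source terms, which allows us to subtract large radiation.

\subsection{Linear results}
Set
$$
\tilde\A=\A-(\A+1)(P_0+P_+),\qquad\mc K=\tilde\A-i(\Delta-1).
$$
Then $\mc K$ maps $\la x\ra^3L^2$ to $\la x\ra^{-3}L^2$. For a $C^1$ path $g(t)\in\mc G$, define
\begin{gather*}
\mu=\big(\dot\alpha/\alpha,\ \dot\Gamma-v\cdot\dot y+|v|^2-\alpha^2,\ \dot v/\alpha,\ \alpha(\dot y-2v)\big),\\
\mc L=\partial_t-i\Delta-\alpha^2g\mc Kg^{-1}.
\end{gather*}
A direct computation gives
\begin{equation}\label{conj}
\mc L(gf)=g\big(\partial_tf+\mu\cdot\mc Df-\alpha^2\tilde\A f\big).
\end{equation}
We use the spaces
\begin{align*}
S^s&=L^\infty H^s\cap L^2W^{s,6},&S^s_*&=L^2W^{s,6/5}+L^{8/5}W^{s,4/3},\\
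Y&=S^0\cap L^8L^4\cap L^\infty X,&Y_*&=S^0_*\cap L^{8/3}L^{4/3}.
\end{align*}

\begin{theorem}\label{linear}
Suppose that $\frac12\le\alpha\le2$ on $[0,T]$ and that $\|\mu\|_{L^2(0,T)}$ is below a small absolute constant. Then, uniformly in $T$,
\begin{equation}\label{linY}
\|\eta\|_Y\les\|\eta(0)\|_{L^2\cap X}+\|\mc L\eta\|_{Y_*}.
\end{equation}
If also $|v|\le V$ and $0\le s\le1$, then
\begin{equation}\label{linS}
\|\eta\|_{S^s}\le C_V\big(\|\eta(0)\|_{H^s}+\|\mc L\eta\|_{S^s_*}\big).
\end{equation}
On each of $X$, $L^2$ and $H^1$,
\begin{equation}\label{poly}
\|e^{t\A}(1-P_+)\|\les\la t\ra,\qquad t\ge0 .
\end{equation}
\end{theorem}

The proof, in Section \ref{linsec}, follows the kernel comparison method of \cite{Be}.

\section{The Nonlinear Result}
\subsection{The modulation equations}
If $\dist_X(\psi,\sol)$ is below a small absolute constant, there is a unique decomposition
\begin{equation}\label{dec}
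\psi=g(\phi+\rho),\qquad P_0\rho=0,\qquad\|\rho\|_X\les\dist_X(\psi,\sol).
\end{equation}
Indeed, for $\psi=g_0(\phi+\rho_0)$ apply the implicit function theorem to $\mathfrak g\mapsto P_0(\mathfrak g^{-1}(\phi+\rho_0)-\phi)$. This map is smooth, because $\mathfrak g$ can be moved onto the test functions. We obtain
\begin{equation}\label{close}
g_0^{-1}g=\id+O(\|P_0\rho_0\|_X).
\end{equation}
Uniqueness holds because $\mathfrak g\phi\to\phi$ in $X$ forces $\mathfrak g\to\id$.

Along an $\dot H^{1/2}$ solution, $g(t)$ is $C^1$. With $\mathfrak n(\rho)=\phi(2|\rho|^2+\rho^2)$, we have
\begin{equation}\label{rho}
\partial_t\rho+\mu\cdot\mc D(\phi+\rho)=\alpha^2\big(\A\rho+i\mathfrak n(\rho)+i|\rho|^2\rho\big).
\end{equation}
Write $r=g\rho$, $\lambda(t)=\lambda(\rho(t))$ and $\ell(t)=\|r(t)\|_{L^4+L^\infty}$. Applying $P_0$ and $P_+$ to \eqref{rho} gives, when $\alpha\sim1$,
\begin{equation}\label{mod}
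|\mu|+|\dot\lambda-\sigma\alpha^2\lambda|\les\|\la x\ra^{-3}\rho\|_2^2+\ell^3\les\ell^2+\ell^3 .
\end{equation}

\subsection{The low frequencies}
Let $z$ solve \eqref{NLS} with data $z_0$, where $\eps=\|z_0\|_Z$ is small. By small data theory, $z$ scatters, $\|z\|_{L^\infty\dot H^{1/2}}\les\|z_0\|_{\dot H^{1/2}}$, and
$$
\||\nabla|^{1/2}z\|_{L^2L^6\cap L^8L^{12/5}}+\|z\|_{L^{8/3}L^{12}\cap L^8L^4\cap L^\infty X}\les\eps .
$$
Also $\|z(t)\|_X\to0$. For $s\in\{\frac12,1\}$ put $\eps_s=\eps+\||\nabla|^sz\|_{L^2L^6\cap L^{8/3}L^4}$. We use $s=1$ only when $z_0\in H^1$.

Write $z=z_{hi}+\sum_{N\le1}z_N$, with $N$ dyadic. Bernstein's inequality and $|z|^2z\in L^2L^{3/2}\cap L^{8/3}L^{4/3}$ give
\begin{equation}\label{bern}
\begin{gathered}
N^2\|z_N\|_{L^2L^6}+\|\partial_tz_N\|_{L^2L^6}\les\eps N^{3/2},\\
\|z_N\|_{L^qL^\infty}\les\eps N^{1-2/q}\quad(2\le q\le\infty),\\
\|\nabla_{t,x}z_N\|_{L^qL^\infty}\les\eps N\quad(2\le q\le\tfrac83).
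\end{gathered}
\end{equation}
In this subsection $g$ is any $C^1$ path on $[0,T]$ such that
\begin{equation}\label{path}
\tfrac12\le\alpha\le2,\qquad\|\mu\|_{L^{4/3}\cap L^{8/3}}\le1 .
\end{equation}
Let $a_N(t)=z_N(t,y(t))$ and $\nu=\min(1,|v|)$.

\begin{lemma}\label{kin}
$\|\nu a_N\|_{L^2\cap L^{8/3}}\les\eps N^{1/12}$.
\end{lemma}
\begin{proof}
The $L^{8/3}$ bound follows from \eqref{bern}. Divide time into intervals $I$ of length $N^{-2}$, and space into cubes $B$ of side $N^{-1}$ and centre $x_B$. Let $\Theta(x)=x/\la x\ra$, whose Jacobian matrix satisfies $\Theta'\ge\la x\ra^{-3}$. Then
$$
\frac d{dt}\big[\Theta(N(y-x_B))\cdot\Theta(v)\big]\ge cN\nu^2\,1_B(y)-C|\mu| .
$$
Since $\|\mu\|_{L^1(I)}\le N^{-1/2}$, the numbers $\tau_B=\int_I\nu^21_B(y)\,dt$ satisfy $\tau_B\les N^{-3/2}$. Also $\sum_B\tau_B\le N^{-2}$. Hence $(\sum_B\tau_B^{3/2})^{2/3}\les N^{-11/6}$.

By the local Bernstein inequality,
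$$
A_I:=\Big(\sum_B\sup_{I\times B}|z_N|^6\Big)^{1/6}\les N^{1/2}\int_I\big(N^2\|z_N\|_6+\|\partial_tz_N\|_6\big)\,dt .
$$
Thus $\sum_IA_I^2\les\eps^2N^2$. H\"older's inequality in $B$ gives $\int\nu^2|a_N|^2\,dt\les N^{-11/6}\sum_IA_I^2\les\eps^2N^{1/6}$.
\end{proof}

Next we describe the response of the soliton to a constant wave. Because the thresholds are regular, the system
\begin{equation}\label{thr}
(-\Delta-2\phi^2)f_1=\phi^2f_2,\qquad(-\Delta+2-2\phi^2)f_2=\phi^2f_1
\end{equation}
has no nonzero solution that vanishes at infinity. The Fredholm alternative for its integral form gives a real solution with $f_2$ Schwartz and $|\nabla^k(f_1-1)|\les\la x\ra^{-1-k}$. For $b\in\mathbb C$ set
$$
\zeta[b]=bf_1+\bar bf_2,\qquad\omega[b]=\zeta[b]-b .
$$
Then $\A\zeta[b]=\zeta[-ib]$. Hence $(\A^2+1)\zeta[b]=0$, which implies $(P_0+P_+)\zeta[b]=0$. Therefore
\begin{equation}\label{omega}
\tilde\A\omega[b]=\omega[-ib]-\mc Kb .
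\end{equation}

Fix a cutoff $\chi$, equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. Let $R_N=N^{-1/24}$ and $\chi_N=\chi(\cdot/R_N)$. Define
$$
b_N=\chi(v)\alpha^{-1}e^{-i\Gamma}a_N,\qquad\beta_N=\dot b_N+i\alpha^2b_N,\qquad z^c=g\sum_{N\le1}\chi_N\omega[b_N].
$$
Put $b=\sum b_N$, $\beta=\sum\beta_N$ and $F^c=\mc L(z+z^c)-i|z|^2z$.

\begin{lemma}\label{corr}
For $\frac83\le q\le\infty$,
\begin{gather}
\|g^{-1}z^c(t)\|_{H^1}+|b(t)|\les\|z(t)\|_X,\qquad\|g^{-1}z^c\|_{L^qW^{1,4}}+\|b\|_{L^q}\les\eps,\label{c1}\\
\|\beta\|_{L^2}+\big\|\la x\ra^{-3}\big(g^{-1}(z+z^c)-\zeta[b]\big)\big\|_{L^2L^2}+\|F^c\|_{Y_*}\les\eps.\label{c2}
\end{gather}
If $|v|\le V$, then $\|F^c\|_{S^s_*}\le C_V\eps_s$.
\end{lemma}
\begin{proof}
The function $\chi_N\omega[b_N]$ has $H^1$ norm $O(R_N^{1/2}|b_N|)$ and $W^{1,4}$ norm $O(|b_N|)$. Together with \eqref{bern} and $|b_N|\les N\|z(t)\|_X$, this proves \eqref{c1}.

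Now let $q\in\{2,\frac83\}$. For $|v|\le2$ we have $\dot\Gamma-\alpha^2=|v|^2+O(|\mu|)$. It follows that
\begin{align*}
|\beta_N|&\les\nu|a_N|+\|\nabla_{t,x}z_N\|_\infty+\eps N|\mu|,\\
|g^{-1}z_N-b_N|&\les\la x\ra\big(\nu|a_N|+\|\nabla z_N\|_\infty\big).
\end{align*}
By Lemma \ref{kin} and $\|z_{hi}\|_{L^2L^6\cap L^{8/3}L^4}\les\eps$,
\begin{equation}\label{zb}
\|\beta_N\|_{L^q}\les\eps N^{1/12},\qquad\|\la x\ra^{-3}(g^{-1}z-b)\|_{L^qL^2}\les\eps .
\end{equation}
Since $\|(1-\chi_N)\omega[b_N]\|_{L^2L^\infty}\les\eps/R_N$, the first two bounds in \eqref{c2} follow.

By \eqref{conj} and \eqref{omega},
\begin{multline*}
g^{-1}F^c=-\alpha^2\mc K(g^{-1}z-b)+\sum_N\Big(\chi_N\omega[\beta_N]+\mu\cdot\mc D(\chi_N\omega[b_N])\\
-\alpha^2[\tilde\A,\chi_N]\omega[b_N]-\alpha^2(1-\chi_N)\mc Kb_N\Big).
\end{multline*}
The function $[\Delta,\chi_N]\omega[b_N]$ has size $R_N^{-3}|b_N|$ and is supported in $|x|\le2R_N$. Hence the $N$-th summand has $W^{1,6/5}\cap W^{1,4/3}$ norm at most
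$$
C\big(R_N^{3/2}|\beta_N|+R_N^{5/2}|\mu||b_N|+R_N^{-1/2}|b_N|\big).
$$
In $L^q_t$ this is $O(\eps N^{1/48})$, which is summable. The first term of $g^{-1}F^c$ is controlled by \eqref{zb}. This proves \eqref{c2}.

If $|v|\le V$, the pointwise bound on $g^{-1}z_N-b_N$ also holds for its gradient, with a factor $C_V$. As $\|z_{hi}\|_{L^2W^{s,6}}\les\eps_s$, the last assertion follows.
\end{proof}

\subsection{Stability}
Let $T_\delta$ be the supremum of the times up to which $\psi$ exists, \eqref{dec} applies, and $|\lambda|<\delta$.

\begin{proposition}\label{stab}
There are $c_0,\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$ and $\psi(0)=g_0(\phi+he_+)+z_0$, where $\alpha_0=1$, $|h|\le\delta/2$ and $\eps=\|z_0\|_Z\le c_0\delta$. Then $\lambda(0)=h+O(\eps)$, and on $[0,T_\delta)$
\begin{gather}
|\alpha-1|+\|\rho-\lambda e_+\|_X\les\eps+\delta^2,\qquad|v|\le|v_0|+3,\label{s1}\\
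\|r\|_{L^8L^4}\les\delta,\qquad\|\dot\lambda-\sigma\alpha^2\lambda\|_{L^2}\les\delta^2,\label{s2}\\
\|r-z-\lambda ge_+\|_{L^\infty H^s}\le C(v_0)(\eps_s+\delta^2).\label{s3}
\end{gather}
Here $C(v_0)$ is locally bounded. If $T_\delta<\infty$, then $\psi$ continues past $T_\delta$ and $\lambda(T_\delta)=\pm\delta$. If $T_\delta=\infty$, then $\psi$ scatters to a soliton, in $H^1$ when $z_0\in H^1$.
\end{proposition}
\begin{proof}
Put $\eta=r-z-z^c-\lambda ge_+$. By local theory, applied to $\psi-z$, it belongs to $Y\cap S^s$ on compact intervals. By \eqref{close}, $g_0^{-1}g(0)=\id+O(\eps)$. Hence $\lambda(0)=h+O(\eps)$ and $\|g_0^{-1}\eta(0)\|_{H^1}\les\eps$.

We argue by continuity. Assume that on $[0,T]$, where $T<T_\delta$,
\begin{equation}\label{boot}
\tfrac12\le\alpha\le2,\qquad\|\eta\|_Y+\|\lambda\|_{L^2}\le\delta':=K\delta .
\end{equation}

\emph{The dispersive part.} The proof of \eqref{c1} used only $\alpha\sim1$. So $r-z$ is $O(\delta')$ in $L^{8/3}L^4\cap L^8L^4$, and $\|\ell\|_{L^{8/3}\cap L^8}\les\delta'$. Therefore
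\begin{equation}\label{ell}
\|\ell^2+\ell^3\|_{L^{4/3}\cap L^{8/3}}+\|\ell^3\|_{L^1}\les\delta'^2 .
\end{equation}
By \eqref{mod}, condition \eqref{path} holds and Theorem \ref{linear} applies. Since $\tilde\A=\A$ on $\rho-\lambda e_+$, equations \eqref{conj} and \eqref{rho} give
\begin{multline}\label{eta}
\mc L\eta=i(|r|^2r-|z|^2z)-F^c\\
+g\big[i\alpha^2\mathfrak n(\rho)-\mu\cdot\mc D(\phi+\lambda e_+)-(\dot\lambda-\sigma\alpha^2\lambda)e_+\big].
\end{multline}
The cubic difference is $O(\delta'^3)$ in $L^{8/5}L^{4/3}\cap L^{8/3}L^{4/3}$. The bracket is $O(\ell^2+\ell^3)$ in $L^1_x\cap L^2_x$. We apply \eqref{linY}, and we integrate the equation for $\lambda$ backward from $T$. The result is
\begin{equation}\label{imp}
\|\eta\|_Y\les\eps+\delta'^2,\qquad\|\lambda\|_{L^2}\les\delta+\delta'^2 .
\end{equation}

\emph{The scale.} Let $\tilde\rho=\rho-\zeta[b]$. By \eqref{c2}, $\|\la x\ra^{-3}\tilde\rho\|_{L^2L^2}\les\delta'$. Define
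$$
q(f,f')=\Im\int\phi^2ff',\qquad B(b,f)=\Re\Big(b\int f_2f\Big).
$$
Pair \eqref{rho} with $\phi$. Since $\la\rho,\phi\ra=\la\A\rho,\phi\ra=0$ and $|\la\mc D\rho,\phi\ra|\les\min(1,\ell)$,
$$
\tfrac12M[\phi]\,\dot\alpha/\alpha=\alpha^2q(\rho,\rho)+O(\ell^3).
$$
The second equation in \eqref{thr} gives, for any $f$,
$$
B(-ib,f)+B(b,\A f)=q(\zeta[b],f).
$$
The form $B(b,\zeta[b'])$ is symmetric in $b,b'$. Taking $f=\zeta[b]$, we get $2B(-ib,\zeta[b])=q(\zeta[b],\zeta[b])$. Thus $W=2B(b,\rho)-B(b,\zeta[b])$ satisfies
\begin{align*}
\dot W&=2B(\dot b,\tilde\rho)+2B(b,\partial_t\rho)\\
&=\alpha^2\big(q(\rho,\rho)-q(\tilde\rho,\tilde\rho)\big)+2B(\beta,\tilde\rho)+O\big(|b|(\ell^2+\ell^3)\big).
\end{align*}
By Lemma \ref{corr} and \eqref{ell},
\begin{equation}\label{drift}
\Big\|\frac d{dt}\big(\tfrac12M[\phi]\log\alpha-W\big)\Big\|_{L^1}\les\delta'^2,\qquad|W(t)|\les\delta'\|z(t)\|_X .
\end{equation}
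For $K$ large and then $\delta_0$ small, \eqref{imp} and \eqref{drift} improve \eqref{boot}. Hence these bounds hold on $[0,T_\delta)$.

Where $|v|\ge2$ we have $b=0$ and $\rho=\tilde\rho$. By \eqref{mod}, the integral of $|\dot v|$ over this set is $O(\delta^2)$. This completes the proof of \eqref{s1} and \eqref{s2}. The assertion for $T_\delta<\infty$ follows from the continuation criterion.

\emph{Regularity.} For $s\in\{\frac12,1\}$, Sobolev embedding gives, on any subinterval $I$,
$$
\||\nabla|^sr\|_{L^{8/3}L^4}+\|r\|_{L^{8/3}L^{12}}\le C(v_0)\big(\eps_s+\delta+\|\eta\|_{S^s(I)}\big).
$$
The Leibniz rule gives $\||\nabla|^s(|f|^2f)\|_{4/3}\les\|f\|_4^2\||\nabla|^sf\|_4$ and
$$
\||\nabla|^s(g\mathfrak n(\rho))\|_{6/5}\le C(v_0)\|r\|_4\big(\||\nabla|^sr\|_4+\|r\|_{12}\big).
$$
By \eqref{eta} and Lemma \ref{corr},
$$
\|\mc L\eta\|_{S^s_*(I)}\le C(v_0)\big(\eps_s+\delta^2+\|r\|_{L^8(I;L^4)}\|\eta\|_{S^s(I)}\big).
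$$
Split $[0,T]$ into $C(v_0)$ intervals on which the last term can be absorbed in \eqref{linS}. We obtain $\|\eta\|_{S^s}\le C(v_0)(\eps_s+\delta^2)$, and \eqref{s3} follows.

\emph{Asymptotics.} Let $T_\delta=\infty$. Then $(\partial_t-i\Delta)\eta\in S^s_*$, so $e^{-it\Delta}\eta$ converges in $H^s$. Next, $z^c\to0$ in $H^1$ by \eqref{c1}, and $\lambda\to0$ because $\lambda,\dot\lambda\in L^2$. Since $z$ scatters, so does $r$. The scale converges by \eqref{drift}. Finally, $P_0\rho=0$ implies
\begin{equation}\label{mom}
P[\psi]=M[\phi]\,v/\alpha+P[r].
\end{equation}
As $P[r]$ converges, so does $v$.
\end{proof}

\subsection{Uniqueness and smoothness of the manifold}
Call a solution \emph{trapped} if $T_{\delta_0}=\infty$. We decrease $\delta_0$ finitely many times below. By scaling, $\alpha_0$ may now be arbitrary.

\begin{proposition}\label{graph}
For $\|z_0\|_Z<c_0\delta_0$, exactly one $h=h_{g_0}(z_0)$ in $[-\delta_0/2,\delta_0/2]$ gives a trapped solution. The function $h_{g_0}$ is $C^\infty$, and $h_{\id}'(0)=-\lambda$.

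Suppose that $\|z_0\|_Z\le c_0\delta$ and $\delta\le\delta_0$. Then $|h_{g_0}(z_0)|<\delta/2$, and the trapped solution has $T_\delta=\infty$. For every other $|h|\le\delta/2$,
\begin{equation}\label{exit}
T_\delta<\infty,\qquad\lambda(T_\delta)=\delta\operatorname{sign}\big(h-h_{g_0}(z_0)\big).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Cones.} Write $d\in X$ as $d=ae_++x$, with $\lambda(x)=0$, and set $|d|=\max(|a|,\|x\|_X)$. Fix $k\ge1$. By \eqref{poly} we may choose $T$ so that
$$
\Lambda:=e^{\sigma T}\ge4\Lambda_c^{k+1},\qquad\Lambda_c:=3+\|e^{T\A}(1-P_+)\|_{X\to X}.
$$
The map $\Psi=e^{-iT}\Upsilon_T$ fixes $\phi$, and $\Psi'(\phi)=e^{T\A}$.

Let $\psi$ and $\tilde\psi$ be global solutions whose $X$-distance to $\sol$ is always at most $\delta'$. Using the parameters of $\psi$, put
$$
t_0=0,\qquad t_{n+1}=t_n+T\alpha(t_n)^{-2},\qquad d_n=g(t_n)^{-1}(\tilde\psi-\psi)(t_n).
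$$
By the symmetries of \eqref{NLS} and \eqref{close}, $d_{n+1}=F_n(d_n)$ as long as $d_n$ is small, where
$$
F_n(d)=\mathfrak g_n\big[\Psi(\phi+\rho(t_n)+d)-\Psi(\phi+\rho(t_n))\big],\qquad\mathfrak g_n=\id+O_T(\delta').
$$
Each $\mathfrak g_n\in\mc G$ is an isometry of $X$, and it moves the vector $e_+$ and the functional $\lambda$ by $O_T(\delta')$. Choose $\delta'\ll\delta_1\ll1$, depending on $k$. On $|d|\le\delta_1$ the maps $F_n$ are uniformly bounded in $C^{k+1}$. There $F_n(d)=a'e_++x'$ satisfies
\begin{equation}\label{cone}
|a'-\Lambda a|\le|d|,\qquad\|x'\|_X\le\Lambda_c|d| .
\end{equation}
Writing $d_n=a_ne_++x_n$, we claim that
\begin{equation}\label{flat}
|a_n|\le\|x_n\|_X\quad\text{whenever }|d_n|\le\delta_1 .
\end{equation}
Otherwise \eqref{cone} preserves the opposite inequality, and $|a_n|$ grows until $\delta_1<|a_m|=|d_m|\le(\Lambda+1)\delta_1$. Closeness of $\tilde\psi$ to $\sol$ gives $d_m=\mathfrak g\phi-\phi+O(\delta')$, with $\mathfrak g=\id+O(|a_m|)$. Since $\lambda(\mc D\phi)=0$, this implies $|a_m|\les a_m^2+\delta'$, a contradiction.

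Apply \eqref{flat}, with $k=1$ and $n=0$, to trapped solutions with data $(h,z_0)$ and $(\tilde h,\tilde z_0)$. For $\delta_0$ small we get
\begin{equation}\label{lip}
|\tilde h-h|\les\|\tilde z_0-z_0\|_X .
\end{equation}
In particular, the trapped value of $h$ is unique.

\emph{Shooting.} Let $H_\pm$ be the set of $h\in[-\delta/2,\delta/2]$ for which $\pm\lambda(t)>\delta/4$ at some $t<T_\delta$. These sets are relatively open, and $\pm\delta/2\in H_\pm$. By \eqref{s2}, from such a time on $\pm\lambda$ grows exponentially until it equals $\delta$. So $H_+$ and $H_-$ are disjoint. Their union has a nonempty complement, on which $T_\delta=\infty$. By uniqueness the complement is a single point, and \eqref{exit} follows.

\emph{Smoothness for small $\|z_0\|_Z$.} Taking $\delta\sim\|z_0\|_Z$ shows that the cone construction of order $k$ applies to trapped solutions once $\|z_0\|_Z$ is small in terms of $k$. We construct a bounded sequence of polynomials $p_n$ on $\ker\lambda$, of degree at most $k$ and with $p_n(0)=0$, such that $\Phi_n(d)=a-p_n(x)$ satisfies
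$$
\Phi_{n+1}\big(F_n(p_n(x)e_++x)\big)=O(\|x\|_X^{k+1}).
$$
By \eqref{cone}, the equation for the linear parts, divided by $\Lambda$, is a fixed point equation in the unit ball of bounded sequences of functionals. Its Lipschitz constant is at most $(2\Lambda_c+1)/\Lambda<1$. In degree $j\ge2$ the equation prescribes $c_np_n^{(j)}-p_{n+1}^{(j)}\circ M_n$ in terms of lower degrees. Here $c_n\ge\Lambda-1-\Lambda_c\geq\frac23\Lambda$, and $M_n$ is linear with $\|M_n\|\le\Lambda_c$. A Neumann series solves it.

On a smaller ball $|d|\le\delta_2\le\delta_1/(\Lambda+1)$ we have $\partial_a(\Phi_{n+1}\circ F_n)\ge\Lambda/2$. Therefore
$$
|\Phi_n(d)|\le\tfrac2\Lambda|\Phi_{n+1}(F_n(d))|+C|d|^{k+1}.
$$
By \eqref{cone} and \eqref{flat}, $|d_n|\le\Lambda_c^n|d_0|$ as long as the right side is at most $\delta_2$. Iterate up to the last such $n$. Since $2\Lambda_c^{k+1}/\Lambda\le\frac12$, we obtain $|\Phi_0(d_0)|\les|d_0|^{k+1}$.

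Now $d_0=g(0)^{-1}[(\tilde h-h)g_0e_++\tilde z_0-z_0]$. Solving for $\tilde h-h$ shows that $h_{g_0}$ has, at each point, a polynomial expansion with uniform remainder $O(\|\tilde z_0-z_0\|_X^{k+1})$. By the converse to Taylor's theorem, $h_{g_0}$ is $C^k$. For $\psi=e^{it}\phi$ we have $F_n'(0)=e^{T\A}$, so the linear parts of $p_n$ vanish. This gives $h_{\id}'(0)=-\lambda$.

\emph{Smoothness in general.} A trapped solution scatters to a soliton, so $\|r(t)\|_Z\to0$. Fix $t$ large in terms of $k$. Nearby data $\tilde\psi_0$ are trapped exactly when
\begin{equation}\label{def}
h_{g(t)}\big(\Upsilon_t\tilde\psi_0-g(t)\phi\big)=0 .
\end{equation}
The left side is $C^k$. Its differential is nonzero, because $h_g(z+\tau ge_+)=h_g(z)-\tau$ for small $\tau$. Thus the graph of $h_{g_0}$ is a $C^k$ hypersurface. In view of \eqref{lip}, $h_{g_0}$ is $C^k$.
\end{proof}

Set $h_0=\delta_0/2$ and $\eps_0=\delta_0^2$. Part 1 of Theorem \ref{main} follows from Propositions \ref{stab} and \ref{graph} with $\delta=\|z_0\|_Z/c_0$, and from \eqref{mom}.

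On $V(\sol)$ we have $|\lambda|\les\eps_0\ll\delta_0$. So a solution that is not trapped leaves $V(\sol)$, which is the first claim of part 3. A solution that stays in $V(\sol)$ has data \eqref{data} with $h=0$, and it is trapped. A solution satisfying \eqref{res} stays in $V(\sol)$ for large $t$. This proves part 4.

\subsection{Scattering}
We prove part 2. Let $h<h_{g_0}(z_0)$. By \eqref{exit} and \eqref{s1}, at the exit time
$$
f:=g^{-1}\psi(T_{\delta_0})=\phi-\delta_0e_++O_X(\delta_0^2).
$$
Define $s_0$ by $e^{\sigma s_0}=\delta_0$, and put $U_s=e^{-is}U(s)$. By \eqref{U}, $|f-U_{s_0}|\les\delta_0^2$.

Take $\Psi$ as above, with $k=1$. On a fixed ball about $\phi$ its Lipschitz constant for $|\cdot|$ is at most $\Lambda^{3/2}$. Fix $s_1$ such that $U_s$ lies in the ball of half that radius for all $s\le s_1$. By induction, as long as $s_0+nT\le s_1$,
$$
|\Psi^n(f)-U_{s_0+nT}|\les\Lambda^{3n/2}\delta_0^2\les\delta_0^{1/2}.
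$$
So some $\Psi^n(f)$ lies within $O(\delta_0^{1/2})$ of the compact arc $\{U_s\mid s_1-T\le s\le s_1\}$. This arc does not depend on $\delta_0$. It lies in the open subset of $X$ on which the $L^8L^4$ norm is globally finite. Hence $\psi$ scatters to zero if $\delta_0$ is small.

\subsection{The virial inequality}
Let $F$ be a continuous function on $\R$ with finite limits at $\pm\infty$. Let $\Phi_*$ be the greatest convex minorant of $\Phi(x)=x^2/2-\int_0^xF$. It is $C^1$, and we set $\Pi F=x-\Phi_*'$. This is the slope-constrained projection of \cite{Y}.

\begin{lemma}\label{proj}
Let $d=\Pi F_1-\Pi F_2$. Then $\|d\|_\infty\le\|F_1-F_2\|_\infty$. If $F_1-F_2\in L^2$, then $d\in L^2$ and $\|d\|_2^2\le\int d\,(F_1-F_2)$.
\end{lemma}
\begin{proof}
The first claim follows from the formula
$$
\Phi_*'(x)=\sup_{a<x}\inf_{b>x}\frac{\Phi(b)-\Phi(a)}{b-a}.
$$
For the second, let $H_j=\Phi_j-\Phi_{j*}\ge0$. Then $H_j'=\Pi F_j-F_j$, and the measure $\Phi_{j*}''\ge0$ is carried by $\{H_j=0\}$. A component $(a,b)$ of $\{H_j>0\}$ satisfies $b-a=F_j(b)-F_j(a)$, so $H_j\to0$ at infinity. As $R\to\infty$,
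$$
\int_{-R}^Rd\,(d-F_1+F_2)=\int_{-R}^Rd\,(H_1-H_2)'=o(1)-\int_{-R}^R(H_1\Phi_{2*}''+H_2\Phi_{1*}'').
$$
The last integral is nonnegative, and the claim follows.
\end{proof}

We quote the properties of Yang's multiplier from \cite[Section 2]{Y}, in the form of \cite[Lemmas 2.1--2.3 and their proofs]{LY}. Let $0\ne\sqrt m\in H^1(\R)$, let $L,\gamma>1$, and put
\begin{gather*}
F(x)=\int_{-\infty}^xm,\qquad f=\frac1\gamma\int_L^{Le^\gamma}\Pi(\kappa F)\,\frac{d\kappa}\kappa,\\
m^*(x)=\sup_{a\in\R}\,2\int_0^1(1-s)m(x+sa)\,ds\ge m(x).
\end{gather*}
Then $0\le f\le Le^\gamma\int m$, $0\le f'\le1$, $f'\in H^1$, and $f'=1$ on $\{m^*\ge1/L\}$. Moreover,
\begin{equation}\label{yang}
|f''|\le\frac{|m'|+|(m^*)'|}{\gamma\,m^*},\qquad\int\frac{|(m^*)'|^2}{m^*}\les\int|(\sqrt m)'|^2 .
\end{equation}

For $0\ne u\in H^1(\R^3)$ and $j=1,2,3$, integrate over the two variables $x'$ other than $x_j$:
$$
m_j=\int|u|^2\,dx',\qquad p_j=2\Im\int\bar u\,\partial_ju\,dx' .
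$$
Let $f_j$ be the multiplier of $m_j$, and define
$$
J(u)=\sum_j\int f_jp_j\,dx_j,\qquad\Omega=\bigcup_j\{x\mid m_j^*(x_j)<1/L\}.
$$
By Lemma \ref{proj}, $J$ is continuous on $H^1$, with $J(0)=0$. Also
\begin{equation}\label{Jb}
|J(u)|\le Le^\gamma M[u]\sum_j\|p_j\|_1\le C_\gamma LM[u]^{3/2}\|\nabla u\|_2 .
\end{equation}
Below, $\dot J$ denotes the upper right derivative of $J(u(t))$.

\begin{lemma}\label{vir}
Let $u\in C(I;H^1\setminus\{0\})$ solve $\partial_tu=i\Delta u+i|u|^2u+G$, with $G\in C(I;L^2)$. Then
$$
\dot J\le\mc V(u)+C_\gamma L(1+M[u])\|G\|_2\|u\|_{H^1},
$$
where, for an absolute constant $C$,
$$
\mc V(u)=12E[u]-2\|\nabla u\|_2^2+C(\gamma^{-1}+L^{-1})\|\nabla u\|_2\|\nabla u\|_{L^2(\Omega)} .
$$
\end{lemma}
\begin{proof}
Fix $j$ and omit it from $m,p,f$. Both $p$ and $m'$ lie in $C(I;L^1\cap L^2)$. With $f$ frozen at the time $t$, the local momentum identity reads
\begin{multline*}
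\frac d{dt}\int fp=\int f'\big(4|\partial_ju|^2-|u|^4\big)\,dx+\int f''m'\,dx_j\\
+\Im\int\big(4f\bar G\partial_ju-2f'\bar uG\big)\,dx .
\end{multline*}
The Gagliardo--Nirenberg inequality on the planes $x_j=\text{const}$ gives
$$
\int(1-f')|u|^4\,dx\les L^{-1}\|\nabla u\|_{L^2(\Omega)}^2 .
$$
Next, $f''=0$ almost everywhere on $\{m^*\ge1/L\}$, and $|m'|^2\le4m\int|\partial_ju|^2dx'$. By \eqref{yang} and Cauchy--Schwarz,
$$
\int|f''m'|\les\gamma^{-1}\|\nabla u\|_2\|\nabla u\|_{L^2(\Omega)} .
$$
As $4\|\nabla u\|_2^2-3\|u\|_4^4=12E[u]-2\|\nabla u\|_2^2$, the sum of the frozen terms has the stated bound.

It remains to treat the variation of $f$. We have $\partial_tF=-p+S$, where $S$ is the primitive of $2\Re\int\bar uG\,dx'$. Thus $F(t+\tau)=F(t)-\tau p^\tau+\tau S^\tau$, where the superscript denotes the average over $[t,t+\tau]$. Apply Lemma \ref{proj} to the two increments in turn. This gives $f(t+\tau)-f(t)=d_1+d_2$, with
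$$
\|d_1\|_2=O(\tau),\qquad\int d_1p^\tau\le0,\qquad\|d_2\|_\infty\le Le^\gamma\tau\|S^\tau\|_\infty .
$$
Consequently
$$
\int\big(f(t+\tau)-f(t)\big)p(t+\tau)\le Le^\gamma\tau\|S(t)\|_\infty\|p(t)\|_1+o(\tau).
$$
Since $\|S\|_\infty\|p\|_1\le4M[u]\|G\|_2\|\nabla u\|_2$, the lemma follows.
\end{proof}

Let $D(u)=\|\nabla u\|_2^2-\|\nabla\phi\|_2^2$ and $\dist(u)=\inf_{\Gamma,y}\|u-e^{i\Gamma}\phi(\cdot-y)\|_{H^1}$. For small $\theta>0$ consider the constraints
\begin{equation}\label{con}
|M[u]-M[\phi]|\le\theta,\qquad(E+\tfrac12M)[u]\le(E+\tfrac12M)[\phi]+\theta^2 .
\end{equation}

\begin{lemma}\label{var}
Condition \eqref{con} implies $\dist(u)\les|D(u)|+\theta$. There are absolute constants $\gamma,L_0,c$ such that, if in addition $L\ge L_0$, $e^{-cL}\le\theta$ and $D(u)\ge50\theta$, then $\mc V(u)\le-D(u)$.
\end{lemma}
\begin{proof}
The first claim is clear unless $|D|+\theta$ is small. As $|D|+\theta\to0$, the functions $u$ form a normalized extremizing sequence for the Gagliardo--Nirenberg inequality. Hence $\dist(u)\to0$; see \cite[Section 2]{DR1}. After a translation and a change of phase, $u=\phi+w$ with $w$ small and $w\perp i\phi,\nabla\phi$. By \eqref{coer} and \eqref{con},
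$$
\|w\|_{H^1}^2\les\theta^2+\la\nabla\phi,\nabla w\ra^2+\|w\|_{H^1}^3 .
$$
Since $2\la\nabla\phi,\nabla w\ra=D-\|\nabla w\|_2^2$, the first claim follows.

If $u$ is close to $e^{i\Gamma}\phi(\cdot-y)$, then $m_j^*(x_j)\gtrsim\la x_j-y_j\ra^{-1}$. So $|x-y|\gtrsim L$ on $\Omega$, and $\|\nabla u\|_{L^2(\Omega)}\les\dist(u)+e^{-cL}\les D$. If $\dist(u)\gtrsim1$, then $D\gtrsim1$ and $\|\nabla u\|_2^2\les D$. In both cases $\|\nabla u\|_2\|\nabla u\|_{L^2(\Omega)}\les D$. Using $6E[\phi]=\|\nabla\phi\|_2^2$ and $E[u]\le E[\phi]+2\theta$, we get
$$
\mc V(u)\le24\theta-2D+C(\gamma^{-1}+L^{-1})D\le-D
$$
when $\gamma$ and $L_0$ are large.
\end{proof}

We fix $\gamma$ and $L_0$ so large that also $\mc V(u)\le12E[u]-\frac32\|\nabla u\|_2^2$ for all $u$.

\subsection{Blowup}
\begin{proposition}\label{blow}
Let $K\ge1$, let $\delta>0$ be small in terms of $K$, and let $A\ge1$. There is $\tau>0$ with the following property. Suppose that $w(t)=e^{it\Delta}w_0$, with $w_0$ Schwartz, and that
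\begin{gather*}
\|w_0\|_{H^1}\le A,\qquad\sup_{t\ge0}\|w(t)\|_{W^{2,4}}\le\tau,\\
\|\psi(0)-w_0-\phi-\delta e_+\|_{H^1}\le K\delta^2 .
\end{gather*}
Then $\psi$ blows up.
\end{proposition}
\begin{proof}
Suppose that $\psi$ is global. Set
$$
u=\psi-w,\qquad k(t)=1+\|\nabla u\|_2^2,\qquad\theta=\delta^{7/5},\qquad L=\delta^{-1/5}.
$$

\emph{Initial values.} We have $\la e_+,\phi\ra=\la i\A e_+,e_+\ra=0$. So $M$ and $E+M/2$ at $u(0)$ differ from their values at $\phi$ by $O(\delta^2)$ and $O(\delta^3)$, respectively. Thus \eqref{con} holds initially with $\theta/2$ in place of $\theta$. Also $D(u(0))=2\delta+O(\delta^2)>50\theta$.

Write $e_+=e_1+ie_2$. Then $p_j=\delta p_j^1+O_{L^1}(\delta^2)$, where $p_j^1=2\int(\phi\partial_je_2-e_2\partial_j\phi)\,dx'$ is odd and Schwartz. With $L_+=-\Delta+1-3\phi^2$, we have $L_+e_1=-\sigma e_2$ and $L_+(3\phi+2x\cdot\nabla\phi)=-4\phi-2\phi^3$. Therefore
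$$
\sum_j\int x_jp_j^1=-2\int e_2(3\phi+2x\cdot\nabla\phi)=-\frac4\sigma\int e_1\phi^3=-\frac4\sigma .
$$
Since $f_j'=1$ on $|x_j|\le cL$, it follows that
\begin{equation}\label{J0}
J(u(0))=-4\delta/\sigma+O(\delta/L+L\delta^2)\le-\delta/\sigma .
\end{equation}

\emph{The effect of $w$.} Constants $C_*$ may depend on $\delta$ and $A$, but not on $\tau\le1$. The conservation laws for $\psi$ give $\|u\|_2\le C_*$ and $\|\psi\|_4^4+\|u\|_4^4\le C_*k$. The source $G=i(|\psi|^2\psi-|u|^2u)$ obeys $\|G\|_2\le C_*\tau k^{1/2}$. By Lemma \ref{vir} and \eqref{Jb},
\begin{equation}\label{JJ}
\dot J\le\mc V(u)+C_*\tau k,\qquad J^2\le C_*k .
\end{equation}
Furthermore,
\begin{align*}
M[u]&=M[\psi]+M[w]-2\la\psi,w\ra,\\
E[u]&=E[\psi]+\tfrac12\|\nabla w\|_2^2-\la\nabla\psi,\nabla w\ra+\tfrac14\big(\|\psi\|_4^4-\|u\|_4^4\big).
\end{align*}
The two pairings have time derivatives $\la i|\psi|^2\psi,w\ra$ and $-\la i|\psi|^2\psi,\Delta w\ra$. Hence $E[u]\le C_*k^{3/4}$, and
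\begin{equation}\label{almost}
|M[u(t)]-M[u(0)]|+|E[u(t)]-E[u(0)]|\le C_*\tau\Big(k(t)+\int_0^tk\Big).
\end{equation}

\emph{Large gradients.} There is a large $k_1=k_1(\delta,A)$ such that, for small $\tau$, we have $\dot J\le-k$ whenever $k\ge k_1$. By \eqref{JJ}, there is $J_1=J_1(\delta,A)$ such that $|J|\ge J_1$ forces $k>k_1$. If $J$ were ever at most $-J_1$, it would remain so and satisfy $\dot J\le-J^2/C_*$. This is impossible for a global solution. Therefore $J>-J_1$ for all $t\ge0$.

\emph{No return.} Fix an absolute $c_1\in(0,1)$ such that $D\ge50\theta$ implies $D\ge2c_1\theta k$. Let $t_1$ be the first time at which
$$
D(u)=50\theta\qquad\text{or}\qquad c_1\theta\int_0^tk=J_1 .
$$
It is finite, since $k\ge1$. For small $\tau$, \eqref{almost} shows that \eqref{con} holds at every $t\le t_1$ with $k(t)\le k_1$. Lemma \ref{var}, \eqref{JJ} and the previous step then give $\dot J\le-c_1\theta k$ on all of $[0,t_1]$.

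Since $-J_1<J(u(t_1))\le J(u(0))<0$, the second alternative cannot occur. Hence $D(u(t_1))=50\theta$, and $\dist(u(t_1))\les\theta$. A soliton at rest has no current, so $\|p_j(t_1)\|_1\les\theta$. By \eqref{Jb},
$$
|J(u(t_1))|\les L\theta=\delta^{6/5},
$$
with an absolute constant. This contradicts \eqref{J0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 3]
Let $\psi_*$ be the trapped solution associated with $z_*\in\mc B\cap H^1$. It satisfies \eqref{res} in $H^1$, with a path $g_*(t)$. Choose $\delta$ small in terms of $\alpha_\infty$ and $v_\infty$. Then choose a Schwartz function $f$ with $\|\psi_+-f\|_{H^1}\le\delta^3$. Finally take $T$ large.

If $\psi(0)$ is close enough to $\psi_*(0)$ in $H^1$, then $T_{\delta_0}>T$ and
$$
\psi(T)=g_*(T)\phi+z_1,\qquad\|z_1-e^{iT\Delta}f\|_{H^1}\le2\delta^3 .
$$
Restart at time $T$. The Strichartz norms of $e^{it\Delta}f$ on $(T,\infty)$, with finite time exponent, tend to zero as $T\to\infty$. So the solution $z$ with $z(T)=z_1$ satisfies
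$$
\eps_1+\|z-e^{it\Delta}f\|_{L^\infty H^1}\les\delta^3 .
$$

Suppose that $h>h_{g_0}(z_0)$. Then $\psi$ exits at level $\delta_0$ with the positive sign. By \eqref{exit}, applied from time $T$, this means $h_{g_*(T)}(z_1)<0$. Hence the restarted solution also exits at level $\delta$ with the positive sign, at some time $t>T$. By \eqref{s3},
$$
\|g(t)^{-1}\psi(t)-w_0-\phi-\delta e_+\|_{H^1}\le K\delta^2,\qquad w_0=g(t)^{-1}e^{it\Delta}f .
$$
Here $K$ depends only on $\alpha_\infty$ and $v_\infty$. By \eqref{s1}, $\|w_0\|_{H^1}$ is bounded independently of $T$, and the forward free evolution of $w_0$ is $O(T^{-3/4})$ in $W^{2,4}$. For large $T$, Proposition \ref{blow} applies.
\end{proof}

\subsection{Global dynamics}
\begin{proof}[Proof of Corollary \ref{global}]
By part 4, a solution starting in $\mc N$ is trapped from some time $t$ on. The left side of \eqref{def} is a smooth function near its initial value, with nonzero differential, on $\dot H^{1/2}$ and on $H^1$. Its zeros lie in $\mc N$, by part 1. Where it is positive, solutions scatter to zero, by part 2. In a small $H^1$ neighborhood, solutions blow up where it is negative, by part 3.
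\end{proof}

\begin{proof}[Proof of Theorem \ref{nine}]
Let $\psi\ne0$. After a boost and a rescaling, $P[\psi]=0$ and $M[\psi]=M[\phi]$. Then \eqref{con} holds at all times, with $\theta^2=\eps_*/M[\phi]$. Choose $L$ as in Lemma \ref{var}. There are three cases on the forward lifespan.

Suppose that $D(\psi)<-50\theta$ throughout. Then $\psi$ is global, and the sharp Gagliardo--Nirenberg inequality gives \eqref{crit}.

Suppose that $D(\psi)>50\theta$ throughout. Then $\dot J\le-D\le-c(1+J^2)$ by Lemmas \ref{vir} and \ref{var} and \eqref{Jb}. So $\psi$ blows up.

Otherwise $\dist(\psi(t_0))\les\theta$ at some time $t_0$. For small $\eps_*$, a translation and a change of phase place $\psi(t_0)$ in the neighborhood of $\phi$ given by Corollary \ref{global}. The trichotomy holds there. Scattering to a soliton takes place in $H^1$, by parts 1 and 4 of Theorem \ref{main}. Negative times follow by conjugation.

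A solution in $\mc N\cap\overline{\mc N}$ falls in the third case, so it suffices to check transversality near $\phi$. At $\phi$ the conormals are $\lambda(f)$ and $\lambda(\bar f)$. They are independent, since $\lambda(e_+)=1$ and $\lambda(e_-)=0$. Radial examples of all nine combinations are given in \cite{NS}.
\end{proof}

\subsection{Failure of analyticity}
We prove part 5. Near $\phi$ in $H^1$, the trapped data are the zeros of $\Phi(\psi)=-h_{\id}(\psi-\phi)$, and $\Phi'(\phi)=\lambda$. By \eqref{poly},
$$
\mc Q(f)=2\int_0^\infty e^{-\sigma t}\lambda\big(i\mathfrak n(e^{t\A}(1-P_+)f)\big)\,dt
$$
is a bounded real quadratic form on $L^2$.

\emph{The second derivative.} Let $f\in H^1$ with $\lambda(f)=0$. The curve $\phi+sf+h_{\id}(sf)e_+$ consists of trapped data. So does its image under $e^{-it}\Upsilon_t$, which has the form $\phi+se^{t\A}f+s^2\varphi(t)+o(s^2)$, with
$$
\dot\varphi=\A\varphi+i\mathfrak n(e^{t\A}f).
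$$
Thus $\lambda(\varphi(t))=-\frac12\Phi''(\phi)[e^{t\A}f]=O(\la t\ra^2)$. Integrating the equation for $\lambda(\varphi)$ from infinity gives
$$
h_{\id}(sf)=-\tfrac12s^2\mc Q(f)+o(s^2).
$$

\emph{A consequence of analyticity.} Let $\mathfrak b_v$ be multiplication by $e^{ivx_2}$, for small real $v$. Boosts preserve trapping, so $\Phi\circ\mathfrak b_v$ vanishes on the curve above. Its second-order term gives
$$
\Phi''(\mathfrak b_v\phi)[\mathfrak b_vf]=c(v)\mc Q(f),\qquad c(v)=\Phi'(\mathfrak b_v\phi)\mathfrak b_ve_+ .
$$
Here $c(0)=1$. Replacing $f$ by $(1-P_+)\mathfrak b_{-v}f$, we get, for every $f\in H^1$,
$$
\mc Q(\mathfrak b_{-v}f)=c(v)^{-1}\Phi''(\mathfrak b_v\phi)\big[f-\lambda(\mathfrak b_{-v}f)\mathfrak b_ve_+\big].
$$
Suppose that $\Phi$ is analytic. Since $\phi$ and $e_\pm$ decay exponentially, the right side is analytic near $v=0$, with values in the bounded quadratic forms on $H^1$.

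Let $\mc S$ be the Hermitian form, linear in its first argument, with $2\mc S(f,f)=\mc Q(f)+\mc Q(if)$. For Gaussians $f_\pm$, the function $\mc S(e^{-ivx_2}f_+,e^{-i\bar vx_2}f_-)$ is entire in $v$. By analytic continuation, it is bounded by $C\|f_+\|_{H^1}\|f_-\|_{H^1}$ on a fixed disc $|v|\le\varrho$. Taking $v=i\varrho$ yields
\begin{equation}\label{off}
|\mc S(f_+,f_-)|\les\|e^{-\varrho x_2}f_+\|_{H^1}\|e^{\varrho x_2}f_-\|_{H^1}.
\end{equation}

\emph{Two colliding wave packets.} Define $a(x)$ by $4\lambda(i\phi\varphi)=\int a\varphi$ for real $\varphi$. It is a nonzero multiple of $\phi\Re e_+$, so its Fourier transform is radial, analytic and not identically zero. Choose $\kappa>\sigma/\varrho$ with $\int ae^{-2i\kappa x_2}dx\ne0$. For large $T$, let
$$
\xi_\pm=(T^2,\mp\kappa,0),\qquad f_\pm=e^{i\xi_\pm\cdot x-|x+2T\xi_\pm|^2/4}.
$$
By \eqref{off},
\begin{equation}\label{upper}
|\mc S(f_+,f_-)|\les T^4e^{-4\varrho\kappa T}\le T^4e^{-4\sigma T}.
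\end{equation}

The free evolutions $w_\pm=e^{it(\Delta-1)}f_\pm$ are
$$
w_\pm=(1+it)^{-3/2}e^{i\xi_\pm\cdot x-it(1+|\xi_\pm|^2)}\exp\Big(-\frac{|x-2(t-T)\xi_\pm|^2}{4(1+it)}\Big).
$$
For each $c>0$ there is $c'>0$ such that
\begin{equation}\label{pulse}
e^{-c|x|}|w_\pm|\les\la t\ra^{-3/2}\exp\big(-c'|x|-c'T^2|t-T|/\la t\ra\big).
\end{equation}
Hence $e^{-\sigma t/2-c|x|}w_\pm$ has $L^qL^2$ norm $O(e^{-\sigma T/2}T^{-3/2-1/q})$ for $q=1,2$. One integration by parts in $x_1$ shows that $e^{-\sigma t/2}\lambda(w_\pm)$ obeys the same $L^q$ bounds with an extra factor $T^{-2}$. These estimates also hold for $w=e^{it(\Delta-1)}f$, where $f$ is any complex combination of $f_\pm$ with bounded coefficients.

By Duhamel's formula,
$$
e^{t\A}(1-P_+)f-w=-P_+w+\int_0^te^{(t-s)\A}(1-P_+)\,i\phi^2(2w+\bar w)\,ds .
$$
By \eqref{poly}, this difference times $e^{-\sigma t/2}$ is $O(e^{-\sigma T/2}T^{-5/2})$ in $L^2L^2$. The term $\phi w^2$ of $\mathfrak n(w)$ does not contribute to the Hermitian part. Polarization gives
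$$
\mc S(f_+,f_-)=\int_0^\infty e^{-\sigma t}\int a\,w_+\bar w_-\,dx\,dt+O(e^{-\sigma T}T^{-9/2}).
$$
Substitute $t=T+s/T$. As $T\to\infty$, $T^3w_+\bar w_-\to e^{-2i\kappa x_2-2s^2}$ pointwise. By \eqref{pulse}, the region $t>2T$ is negligible and dominated convergence applies to the rest. Therefore
$$
T^4e^{\sigma T}\mc S(f_+,f_-)\to\sqrt{\pi/2}\int ae^{-2i\kappa x_2}\,dx\ne0 .
$$
This contradicts \eqref{upper}, and completes the proof of Theorem \ref{main}.

\section{Linear estimates}\label{linsec}
\begin{proof}[Proof of Theorem \ref{linear}]
Let $\eta_0$ solve $(\partial_t-i\Delta)\eta_0=\mc L\eta$, with $\eta_0(0)=\eta(0)$. Use the time variable $s=\int_0^t\alpha^2$. Put $\xi=\la x\ra^{-3}g^{-1}\eta$, and define $\xi_0$ likewise from $\eta_0$. Duhamel's formula becomes $\xi=\xi_0+\mc T\xi$, where
\begin{gather*}
\mc T\xi(s)=\int_0^s\la x\ra^{-3}\mc U(s,s')\mc K\la x\ra^3\xi(s')\,ds',\\
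\mc U(s,s')=g(t)^{-1}e^{i(t-t')\Delta}g(t').
\end{gather*}
Let $\mc T_0$ be the same operator with $e^{i(s-s')(\Delta-1)}$ in place of $\mc U$. By Duhamel's formula, $(1-\mc T_0)^{-1}-1$ is convolution with $\la x\ra^{-3}e^{s\tilde\A}\mc K\la x\ra^3$. Here
$$
e^{s\tilde\A}=e^{s\A}P_c+e^{-\sigma s}P_-+e^{-s}(P_0+P_+).
$$
By \eqref{disp} this kernel is integrable in the $L^2$ operator norm. So $(1-\mc T_0)^{-1}$ is bounded on $L^qL^2$ for every $1\le q\le\infty$.

We compare $\mc T$ with $\mc T_0$. The free dispersive estimate gives
$$
\|\la x\ra^{-3}\mc U(s,s')\la x\ra^{-3}\|_{L^2\to L^2}\les\la s-s'\ra^{-3/2}.
$$
A Galilean transformation of the whole path changes neither $\mc U$ nor $\mu$. In computing $\mc U(s,s')$ we may therefore assume $v(t')=0$. Fix $\tau=s-s'>0$. Integrating the definition of $\mu$ shows that $\mc U(s,s')=\mathfrak g\,e^{i\tau'(\Delta-1)}$, where $\mathfrak g\to\id$ in $\mc G$ and $\tau'\to\tau$ as $\|\mu\|_{L^2}\to0$. The convergence is uniform in $s'$ and in the path.

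The explicit kernel shows that $\la x\ra^{-3}\mathfrak g\,e^{i\tau'(\Delta-1)}\la x\ra^{-3}$ depends continuously on $\mathfrak g$ and $\tau'>0$, in the Hilbert--Schmidt norm. Dominated convergence in $\tau$ and Young's inequality show that $\mc T-\mc T_0$ is small on $L^qL^2$. Consequently
\begin{equation}\label{loc}
\|\xi\|_{L^qL^2}\les\|\xi_0\|_{L^qL^2},\qquad1\le q\le\infty .
\end{equation}

The term $g\mc Kg^{-1}\eta$ is bounded in $L^1_x\cap L^2_x$ by $\|\xi\|_2$. Thus \eqref{loc} with $q=2$, together with the free Strichartz estimates, proves \eqref{linS} at regularity zero. Using $q=8$ as well, that term is controlled in $Y_*$. Then \eqref{kato} gives \eqref{linY}.

Next,
$$
\mc L\nabla\eta=\nabla\mc L\eta+\alpha^2[\nabla,g\mc Kg^{-1}]\eta .
$$
The commutator maps $L^6$ to $L^{6/5}$, with norm at most $C_V$. This proves \eqref{linS} at regularity one, and interpolation gives the remaining cases.

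Finally take $g(t)=e^{it}$, so that $\mu=0$. By \eqref{linS}, $e^{t\tilde\A}$ is uniformly bounded on $L^2$ and $H^1$. By \eqref{loc} with $q=8$, H\"older's inequality in time and \eqref{kato}, its norm on $X$ is $O(\la t\ra^{1/4})$. Since
$$
e^{t\A}(1-P_+)=e^{t\tilde\A}(1-P_0-P_+)+(1+t\A)P_0,
$$
estimate \eqref{poly} follows.
\end{proof}

\end{document}
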